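# MICROLOCAL $K$-THEORY AND LAGRANGIAN CYCLES

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $X$ be a compact real analytic manifold of dimension $n\ge1$, $q:T^*X\to X$ its cotangent bundle, and $S\subset T^*X$ the unit cosphere bundle. Let $R$ be an associative ring and $\mathcal P\subset D^b(R)$ an essentially small thick subcategory, for instance that of perfect complexes. Write $\mathcal P(X)$ for the category of constructible complexes with stalks in $\mathcal P$. For an open $E\subset T^*X$, let $\mathcal P^\mu(E)$ be its Verdier quotient by the complexes whose micro-support misses $E$.

The main theorem of Beilinson's article ([B] 4.2) provides a morphism of spectra, natural in $E$,
$$\varepsilon^\mu:K(\mathcal P^\mu(E))\to R\Gamma(E,q^*K^!_X).\tag{0.1.1}$$
Here $K=K(\mathcal P)$, and $K^!_X$ is the dualizing sheaf with coefficients in $K$. For $E=T^*X$, the composition with the trace is $R\Gamma$; this lifts the Dubson–Kashiwara formula to spectra. The source of (0.1.1) is not computed there. Remark (i) of [B] 4.2 asks whether $\mathcal P^\mu(E)$ is Karoubian, globally or locally, and whether $\varepsilon^\mu$ extends to the idempotent completions.

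We show that $\varepsilon^\mu$ computes microlocal $K$-theory once supports are remembered. Let $\mathcal M$ be the sheaf of categories associated with $\mathcal P^\mu$; its sections are the *constructible microsheaves*. For a spectrum $C$, define the sheaf of *Lagrangian cycles with coefficients in $C$* by
$$\mathcal L(C):=\operatorname{colim}_\Lambda R\Gamma_\Lambda(q^*C^!_X),$$
where $\Lambda$ runs over the closed conic subanalytic isotropic subsets of $T^*X$. We will see that $\mathcal L:=\mathcal L(\mathbb Z)$ is Kashiwara's sheaf of Lagrangian cycles. The results are:

(a) $\varepsilon^\mu$ lifts to an *equivalence* between the sheafification of $K(\mathcal P^\mu)$ and $\mathcal L(K)$. The homotopy sheaves are $\mathcal L\otimes K_j(\mathcal P)$.

(b) For non-connective $K$-theory and every locally closed $A\subset S$, one has
$$K(\mathcal M(A))\xrightarrow{\ \sim\ }R\Gamma(A,\mathcal L(K)).\tag{0.1.2}$$
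This covers every open conic set disjoint from the zero section. For compact $A$, one may replace $K$ by any localizing invariant with values in spectra that commutes with filtered colimits.

(c) The $\varepsilon$-class is the only obstruction to extension. If $B\subset A\subset S$ are compact, a microsheaf $F$ on $B$ extends to $A$ if and only if the generalized cohomology class $\varepsilon^\mu(F)$ does. There is a similar criterion for a cycle to be the characteristic cycle of a microsheaf. For $R=\mathbb Z$ and $n\ge6$, some cycles fail it.

(d) The categories $\mathcal P^\mu(E)$ are locally Karoubian, and $\varepsilon^\mu$ extends to their idempotent completions. If $n\ge2$ and $K_0(\mathcal P)\ne0$, then some $\mathcal P^\mu(E)$ is not Karoubian. This answers the questions above.

*Example.* For $A=S$, formula (0.1.2) gives
$$K(\mathcal M(S))\simeq\operatorname{Cone}\big(R\Gamma(X,K)\to K(\mathcal P(X))\big).\tag{0.1.3}$$

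Idea of the proof: convolution with a small truncated cone replaces a sheaf, near a given covector, by a sheaf with small micro-support that maps to it. The same operator acts on constructible functions, and comparing the two actions gives (a). It also shows that restriction of microsheaves to a compact subset is a localization up to summands, which gives descent and (b). For (c) we fill isotropic cycles by isotropic chains.

*Remarks.* (i) One cannot replace $\mathcal M$ by $\mathcal P^\mu$ in (b). If $X$ is a circle and $R$ is a field, a single point of $S$ is a cycle on $S$ that comes from no complex on $X$.

(ii) Formula (0.1.2) also holds on the zero section (4.3). It fails for some open conic sets that meet the zero section (6.2).

**0.2.** Kashiwara identified constructible functions with Lagrangian cycles on all of $T^*X$ ([K], [KS] 9.7). Beilinson identified $K(\mathcal P(X))$ with $K$-valued constructible functions ([B] 3.3). Bai and Haine [BH] computed localizing invariants of sheaves constructible for a fixed stratification. For categories of all sheaves, Efimov [E] found that the answer is compactly supported cohomology. He and Zhang [Z] also treated translation-invariant micro-support conditions on a vector space. The stack of microsheaves is discussed in [Gu] and [CKNS]. I know of no earlier computation of the $K$-theory of $\mathcal M$.

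Several ideas are borrowed. Our convolution is a truncation of the microlocal cut-off of [KS] 5.2, and its kernel is much like a lens of [B]. The passage from localization to descent follows Thomason and Trobaugh [TT], with compact subsets used as in [E]. The proposition in 5.2 is a subanalytic, homological relative of Gromov's approximation by horizontal polyhedra [Gr]. The example in 6.1 is modelled on the quiver attached to a nodal cubic in [BD].

Our formulas let the Lagrangian vary. The problem for one fixed singular Lagrangian, raised in [BH], is not treated here.

**0.3.** *The contents.* Sections 1 and 2 are preparatory. We prove (a) and the positive half of (d) in §3, (b) in §4, and (c) in §5. The counterexamples are in §6.

*Notation:* Categories are small stable $\infty$-categories, and functors are derived. We view $X$ as the zero section $i:X\hookrightarrow T^*X$. For a locally closed $Y$, we write $F_Y$ for $F|_Y$ extended by zero. An *isotropic set* is a closed conic subanalytic isotropic subset of a cotangent bundle, with compact projection to the base.

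## 1. A categorical reminder

**1.1.** Call an exact functor $u:\mathcal A\to\mathcal B$ a *Karoubi quotient* if $\mathcal A/\ker u\to\mathcal B$ is fully faithful and every object of $\mathcal B$ is a summand of an object in the image. By Thomason's theorem ([T] 2.1), an object of $\mathcal B$ then lies in the essential image if and only if its class comes from the Grothendieck group of $\mathcal A$.

An *invariant* is a functor $K$ from categories to spectra that commutes with filtered colimits and takes semi-orthogonal decompositions to direct sums. It is *localizing* if $K(\ker u)\to K(\mathcal A)\to K(\mathcal B)$ is a fiber sequence for every Karoubi quotient. We also write $K$ for $K(\mathcal P)$, and $K_j$ for $\pi_jK$.

Connective $K$-theory, which is used in [B], is an invariant. Non-connective $K$-theory and $THH$ are localizing [BGT]. On Karoubian categories the two $K$-theories agree in degrees $\ge0$. Non-connective $K$-theory commutes with arbitrary products [KW].

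**Lemma.** *Karoubi quotients are stable under products and base change. Hence a localizing invariant preserves cartesian squares obtained by base change of a Karoubi quotient.*

*Proof.* The functor $u$ is a Karoubi quotient if and only if:

(i) every morphism $uH\to uF$ has the form $u(s)^{-1}u(f)$, where $f:H\to F_1$, $s:F\to F_1$, and $u(s)$ is invertible;

(ii) $F\oplus F[1]$ lies in the essential image for every $F\in\mathcal B$.

Indeed, (i) says that $\mathcal A/\ker u\to\mathcal B$ is full on homotopy categories, and a full conservative exact functor is faithful. For (ii), if $F$ is a summand of $uG$, then $F\oplus F[1]$ is the cone of an idempotent of $uG$.

Both conditions pass to products, and (ii) clearly passes to $\mathcal A\times_{\mathcal B}\mathcal B'\to\mathcal B'$. For (i), take objects $(H,H')$, $(F,F')$ and a morphism $g:H'\to F'$. Write the image of $g$ in $\mathcal B$ as $u(s)^{-1}u(f)$. Then $u(s)$ makes $(F_1,F')$ an object of the fiber product, and $(f,g)$, $(s,\mathrm{id})$ give the required fraction. Finally, base change preserves the kernel. $\square$

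**1.2.** Our spaces are locally closed subsets of manifolds, and our sheaves take values in spectra or in categories. We write $\mathcal F(A)$ or $R\Gamma(A,\mathcal F)$ for the sections of $\mathcal F|_A$. We use the following facts ([Lu] 7.2.3, 7.3).

Equivalences are detected on stalks. Sections satisfy Mayer–Vietoris for pairs of closed subsets. Sections over a compact set commute with filtered colimits. A sheaf is the same as a contravariant functor on compact subsets that vanishes on $\emptyset$, satisfies Mayer–Vietoris, and whose value on $A$ is the colimit of its values on the compact neighborhoods of $A$.

If a sheaf of categories has Karoubian stalks, then its categories of sections are Karoubian. Indeed, a splitting of an idempotent spreads from a stalk to a neighborhood. The local splittings glue, since the space of splittings of a coherent idempotent is empty or contractible.

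## 2. Microlocal preliminaries

This section supplies two geometric tools: a cut-off operator, and a cell structure on large isotropic sets.

**2.1.** We need the following facts from [KS]. Micro-supports are those of the underlying complexes of abelian sheaves.

(i) The micro-support of a compactly supported constructible complex is isotropic (8.4.2). A complex whose micro-support lies in the zero section is locally constant (5.4.5).

(ii) Let $\Lambda$ be isotropic. For a subanalytic submanifold $Y$, there is a dense open subanalytic subset of $Y$ over which $\Lambda$ lies in the conormal bundle of $Y$. An analytic function $t$ takes finitely many values on $\{y:dt(y)\in\Lambda\}$ (§8.3).

(iii) The characteristic cycle $CC$ identifies the sheaf $CF$ of constructible functions with the direct image under $q$ of the sheaf of Lagrangian cycles (§9.7). Write $|g|$ for the support of $CC(g)$. If $g=\chi(G)$, then $|g|\subset SS(G)$.

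(iv) Let $V$ be a vector space. For subsets of $T^*V=V\times V^*$ put
$$\Lambda*\Lambda':=\{(y+y',\xi):(y,\xi)\in\Lambda,\ (y',\xi)\in\Lambda'\}.$$
Convolution of compactly supported constructible complexes and functions satisfies
$$SS(G*F)\subset SS(G)*SS(F),\qquad |g*f|\subset|g|*|f|.\tag{2.1.1}$$
This follows from the formulas for external products and proper direct images (5.4.1 and 5.4.4 for complexes; (9.4.1) and 9.4.2 for cycles).

(v) By a *cone* $\gamma\subset V$ we mean a closed convex polyhedral cone that has non-empty interior and contains no line. Set $\gamma^\circ=\{\xi:\xi|_\gamma\ge0\}$. Then
$$SS(\mathbb Z_\gamma)=\{(z,\xi)\in\gamma\times\gamma^\circ:\xi(z)=0\},$$
and $SS(\mathbb Z_{\gamma\smallsetminus0})$ misses $V\times\operatorname{Int}\gamma^\circ$ (5.3.1, 5.2.3).

A *chart* will be an analytic identification of an open subset of $X$ with $V=\mathbb R^n$. Compactly supported objects on $V$ are extended by zero to $X$.

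**2.2. Lemma.** *Let $p=(0,t)\in T^*V$ with $t\neq0$, and let $D$ be an open conic neighborhood of $p$. There is an open ball $W$ about $0$ with the following property. For every isotropic $\Lambda\subset T^*V$ there is a bounded locally closed semialgebraic set $L\ni0$ such that the functor $QF:=\mathbb Z_L*F$, with its natural morphism $QF\to F$, satisfies for compactly supported constructible $F$:*

*(i) if $SS(F)\subset\Lambda$, then $p\notin SS(\operatorname{Cone}(QF\to F))$;*

*(ii) if $SS(F)\cap D=\emptyset$, then $QF$ is constant on $W$;*

*(iii) if $F$ is supported in $\bar W$, then the non-zero covectors of $SS(QF)$ lie in $D$.*

*Assertions (i) and (ii) also hold for constructible functions $g$, with $Qg=1_L*g$ and with $|\cdot|$ in place of $SS$.*

*Proof.* Choose $W$ and a cone $\gamma$ with $t\in\operatorname{Int}\gamma^\circ$ and $2\bar W\times(\gamma^\circ\smallsetminus0)\subset D$. Put $L=\gamma\cap\{t<c\}$. Take $c>0$ so small that $\bar L\subset W$, and such that $t(y)\neq-c$ whenever $(y,t)\in\Lambda$. The last condition excludes finitely many $c$, by 2.1(ii).

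Both factors of $\mathbb Z_L=\mathbb Z_\gamma\otimes\mathbb Z_{\{t<c\}}$ have micro-support in $V\times\gamma^\circ$. Hence $SS(\mathbb Z_L)\subset\bar L\times\gamma^\circ$ ([KS] 5.4.14). Now (2.1.1) gives (iii). It also shows that, in case (ii), $SS(QF)$ has no non-zero covector over $W$.

The fiber of $QF\to F$ is $\mathbb Z_{L\smallsetminus0}*F$. By 2.1(v), a point $(z,t)$ of $SS(\mathbb Z_{L\smallsetminus0})$ has $t(z)=c$. So $p\notin SS(\mathbb Z_{L\smallsetminus0})*\Lambda$, which proves (i). For functions use the same estimates and 2.1(iii). $\square$

**2.3. Lemma.** *Let $\Lambda$ be an isotropic set lying over a compact subanalytic $B\subset V$. Let $D=U\times\Theta$, where $U\subset V$ is open and subanalytic, and $\Theta\subset V^*$ is open, convex, conic and semialgebraic. There is an isotropic $\Lambda'\supset\Lambda$ lying over $B$, with a finite closed filtration whose successive differences $N$ are contractible $n$-dimensional submanifolds, and each $N\cap D$ is empty or contractible.*

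*Proof.* We construct closed subanalytic sets $B=B_n\supset\dots\supset B_{-1}=\emptyset$, with $\dim B_d\le d$, such that $B_d\smallsetminus B_{d-1}$ is a finite disjoint union of smooth $d$-cells.

Suppose $B_d$ is known. Let $\Lambda_d$ be the union of $\Lambda$ and the closures of the conormal bundles of the cells already chosen. By 2.1(ii), the $d$-dimensional regular locus of $B_d$ has a dense open subanalytic subset $Y$ over which $\Lambda_d\subset T_Y^*V$. Triangulate $B_d$ compatibly with $Y$, with $U$, and with the set of points of $Y$ whose conormal space meets $\Theta$. Let $B_{d-1}$ be the $(d-1)$-skeleton. The new cells are the open $d$-simplices; they are open in $B_d$ and lie in $Y$.

Let $\Lambda'$ be the union of the conormal bundles $N=T^*_\sigma V$ of all cells $\sigma$. It contains $\Lambda$. It is closed, since a limit point over a $d$-cell $\sigma$ lies in $\Lambda_d$ or in the closure of $T^*_\sigma V$, hence in $T^*_\sigma V$. Filter it by adding the cells in order of increasing dimension. If $N\cap D$ is non-empty, it is open in $N$ and has a non-empty convex fiber over every point of $\sigma$. So it is contractible. $\square$

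**2.4.** For a spectrum $C$, both $q^*C^!_X$ and $q^!C_X$ are the twist of $C$ by the fiberwise one-point compactification of $TX\cong T^*X$. We identify them. Then $R\Gamma_X(q^!C_X)=i_*C_X$, and we fix the sign so that $1\in i_*\mathbb Z_X$ is $CC(1_X)$. Let $\mathbb S$ be the sphere spectrum.

**Proposition.** *(i) $\mathcal L=\mathcal L(\mathbb Z)$ lies in degree $0$, so it is the sheaf of Lagrangian cycles. It is generated by its global sections.*

*(ii) $\mathcal L(C)=\mathcal L(\mathbb S)\otimes C$, and $\pi_j\mathcal L(C)=\mathcal L\otimes\pi_jC$.*

*(iii) For an abelian group $G$, the inclusion $i_*G_X\to\mathcal L\otimes G$ becomes an equivalence after applying $q_!$.*

*(iv) An endomorphism of $\mathcal L\otimes G$ that vanishes on $i_*G_X$ is zero.*

*Proof.* Our sheaves are conic. So a stalk of $\mathcal L(C)$ is a filtered colimit of spectra $R\Gamma_{\Lambda'}(D,q^!C_X)$, with $D$ and $\Lambda'$ as in 2.3. The sheaf $q^!C_X$ is locally constant with fiber $C[n]$, and each $N$ has codimension $n$. Thus such a spectrum has a finite filtration, natural in $C$, with one graded piece $C$ for each non-empty $N\cap D$. It is therefore the tensor product of $C$ with its value at $\mathbb S$. That value is a finite sum of copies of $\mathbb S$, because $\pi_{-1}\mathbb S=0$. This proves (ii) and the first part of (i).

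For $C=\mathbb Z$, restriction from $T^*X$ to $D$ is surjective on graded pieces, and all of them lie in degree $0$. This finishes (i).

For conic complexes, $q_!=i^!$ ([KS] 3.7.5). So $q_!R\Gamma_\Lambda q^!G_X=G_X$ whenever $\Lambda\supset X$. Passing to the colimit gives (iii).

Let $\psi$ be as in (iv). By (iii) and adjunction, its composition with $\mathcal L\otimes G\to q^!G_X$ vanishes in the derived category. Each $R\Gamma_\Lambda q^!G_X$ lies in cohomological degrees $\ge0$, since $\dim\Lambda\le n$. Hence its $H^0$, call it $\mathcal L_\Lambda$, is the subsheaf of sections of $\mathcal L\otimes G$ supported on $\Lambda$. So $\psi$ preserves $\mathcal L_\Lambda$. Moreover,
$$\operatorname{Hom}(\mathcal L_\Lambda,\mathcal L_\Lambda)=\operatorname{Hom}(\mathcal L_\Lambda,R\Gamma_\Lambda q^!G_X)=\operatorname{Hom}(\mathcal L_\Lambda,q^!G_X).$$
Thus $\psi$ vanishes on every $\mathcal L_\Lambda$. $\square$

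## 3. $K$-spectra of microlocal germs

Here we prove 0.1(a), for an arbitrary invariant $K$. Let $\mathcal K$ be the sheaf on $T^*X$ associated with $K(\mathcal P^\mu)$. Its stalk at $p$ is $K(\mathcal M_p)$, where
$$\mathcal M_p=\mathcal P(X)/\{F:p\notin SS(F)\}.$$
So $\mathcal K$ is also the sheafification of $K(\mathcal M)$.

**3.1.** Taking stalks gives an isomorphism
$$K_j(\mathcal P(X))\cong CF(X)\otimes K_j.\tag{3.1.1}$$
This is [B] 3.3. The proof applies to every invariant: the complexes constructible for a fixed triangulation have a semi-orthogonal decomposition into copies of $\mathcal P$, and one passes to the colimit over triangulations.

The same holds for the category $\mathcal D$ of compactly supported complexes on a chart, and for the category of germs of complexes at $x\in X$. The latter category is Karoubian. It equals $\mathcal M_x$, because $\operatorname{Hom}(F_W,G)=\operatorname{Hom}(F|_W,G|_W)$ for an open ball $W\ni x$, and $F_W\to F$ is invertible near $x$.

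If $G$ is a constructible complex of abelian groups with perfect stalks, the functor $G\otimes-:\mathcal P\to\mathcal P(X)$ sends $a\in K_j$ to $\chi(G)\otimes a$. Consequently the functor $Q$ of 2.2 acts on $K_j(\mathcal D)$ by convolution with $1_L$.

**3.2. Proposition.** *Every $\mathcal M_p$ is Karoubian. The map $CF(X)\otimes K_j\to K_j(\mathcal M_p)$ is surjective, and its kernel is that of $CC:CF(X)\otimes K_j\to\mathcal L_p\otimes K_j$. Hence*
$$CC:\pi_j\mathcal K\xrightarrow{\ \sim\ }\mathcal L\otimes K_j.\tag{3.2.1}$$

*Proof.* On the zero section use 3.1 and 2.1(iii). Otherwise choose a chart centered at $x=q(p)$. We may work in $\mathcal D$, again because $F_W\to F$ is invertible near $x$. With subscripts denoting micro-support conditions,
$$\mathcal M_p=\operatorname{colim}_{\Lambda,D}\ \mathcal D_\Lambda/\mathcal D_{\Lambda\smallsetminus D},\tag{3.2.2}$$
where $\Lambda$ runs over isotropic sets and $D$ over open conic neighborhoods of $p$.

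Given $(\Lambda,D)$, choose $Q$ as in 2.2. The stalk functor $\mathcal M_x\to\mathcal P$ is right adjoint to the constant sheaf functor. So we have an exact functor
$$Q':\mathcal D_\Lambda\to\mathcal M_x,\qquad Q'F=\operatorname{Cone}\big((QF)_x\to QF\big),$$
where $(QF)_x$ is viewed as a constant complex. By 2.2(ii), $Q'$ kills $\mathcal D_{\Lambda\smallsetminus D}$. By 2.2(i), the natural morphisms $F\leftarrow QF\to Q'F$ are invertible in $\mathcal M_p$. Therefore *each functor $\mathcal D_\Lambda/\mathcal D_{\Lambda\smallsetminus D}\to\mathcal M_p$ factors through $\mathcal M_x\to\mathcal M_p$.*

An idempotent in the homotopy category of $\mathcal M_p$ comes from a term of (3.2.2). So it comes from $\mathcal M_x$, and it splits. In the same way, $K_j(\mathcal M_x)\to K_j(\mathcal M_p)$ is surjective. It remains to compare the kernels.

Suppose $f=\sum g_k\otimes a_k\in K_j(\mathcal D)$ vanishes in $K_j(\mathcal M_p)$. Choose $(\Lambda,D)$ such that all $|g_k|$ lie in $\Lambda$, and $f$ has a lift to $K_j(\mathcal D_\Lambda)$ that vanishes in $K_j(\mathcal D_\Lambda/\mathcal D_{\Lambda\smallsetminus D})$. Then $Q'f=0$, so $Qf$ is constant near $x$. By 2.2(i) for functions, $CC(f)_p=CC(Qf)_p=0$.

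Conversely, $CF(X)\to\mathcal L_p$ is surjective by 2.4(i). So the kernel of $CC$ is generated by elements $g\otimes a$ with $p\notin|g|$. We may assume that $g=\chi(G)$, with $G$ compactly supported in the chart. Apply 2.2 with $\Lambda=SS(G)$ and $D$ disjoint from $|g|$. By (i) for complexes, $g\otimes a$ and $Qg\otimes a$ have the same image in $K_j(\mathcal M_p)$. By (ii) for functions, $Qg$ is constant near $x$. Since constant complexes vanish in $\mathcal M_p$, the image is zero. $\square$

By 1.2, every $\mathcal M(E)$ is Karoubian, so it receives the idempotent completion of $\mathcal P^\mu(E)$. The morphism (0.1.1) factors through $K(\mathcal M(E))\to\mathcal K(E)$, because its target is a sheaf. This proves the first sentence of 0.1(d).

**3.3.** For isotropic $\Lambda$, let $\mathcal K_\Lambda$ be the sheaf associated with $E\mapsto K(\mathcal P(X)_\Lambda/\mathcal P(X)_{\Lambda\smallsetminus E})$. It is supported on $\Lambda$, and $\mathcal K=\operatorname{colim}\mathcal K_\Lambda$. For any morphism $e:\mathcal K\to q^!K_X$, the restriction to $\mathcal K_\Lambda$ factors uniquely through $R\Gamma_\Lambda q^!K_X$. In the colimit we get a canonical lift $\tilde e:\mathcal K\to\mathcal L(K)$.

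**Theorem-construction.** *(i) There is a natural morphism $\varepsilon:\mathcal K\to q^!K_X$ whose lift $\tilde\varepsilon:\mathcal K\to\mathcal L(K)$ is an equivalence. On homotopy sheaves, $\tilde\varepsilon$ is (3.2.1).*

*(ii) Every morphism $\mathcal K\to q^!K_X$ is $q^!(u)\circ\varepsilon$ for an essentially unique endomorphism $u$ of $K_X$.*

*(iii) For connective $K$-theory and Beilinson's $\varepsilon^\mu$, this $u$ is invertible. Hence the lift of $\varepsilon^\mu$ is an equivalence.*

*Proof.* Constant complexes define a morphism $s:i_*K_X\to\mathcal K$. Under (3.2.1), it induces the inclusions $i_*(K_j)_X\to\mathcal L\otimes K_j$. The functor $q_!$ has finite cohomological dimension. So 2.4(iii) shows that
$$q_!s:K_X\to q_!\mathcal K\tag{3.3.1}$$
is an equivalence. Define $\varepsilon$ as the adjoint of its inverse. Then (ii) holds by adjunction.

By construction, $\tilde\varepsilon s$ is the canonical morphism $i_*K_X\to\mathcal L(K)$. Thus $\pi_j\tilde\varepsilon$, viewed through (3.2.1) as an endomorphism of $\mathcal L\otimes K_j$, is the identity on $i_*(K_j)_X$. By 2.4(iv) it is the identity. This proves (i).

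For (iii), take $\Lambda=T^*_xX$. Skyscrapers at $x$ and a morphism $e$ give
$$K\to R\Gamma(T^*X,\mathcal K_\Lambda)\xrightarrow{\ e\ }R\Gamma_\Lambda(T^*X,q^*K^!_X)=R\Gamma_x(X,K^!_X)\xrightarrow[\ \sim\ ]{tr}K.$$
For $e=\varepsilon$, the composition is an equivalence by (i), since $CC(1_x)$ generates the cycles on $\Lambda$. For $e=\varepsilon^\mu$ it is the identity, since $tr\circ\varepsilon^\mu=R\Gamma$ on $K(\mathcal P(X))$ ([B] 4.1 and (4.2.2)). Hence $u$ is invertible at every $x$. $\square$

## 4. Descent and the global formula

Here we prove 0.1(b). Throughout, $A$ is a locally closed subset either of $S$ or of the zero section.

**4.1. Lemma.** *Let $F\in\mathcal M(A)$, and let $N$ be an open neighborhood of $p$ in $A$. There is $G\in\mathcal P(X)$ with $SS(G)\cap A\subset N$, together with a morphism $G\to F$ in $\mathcal M(A)$ that is invertible at $p$.*

*Proof.* After shrinking $N$, the object $F|_N$ comes from some $F'\in\mathcal P(X)$. If $A\subset X$, take $G=F'_W$ for a small ball $W$. If $A\subset S$, choose $D$ with $D\cap A\subset N$, and $W$ as in 2.2. Take $G=Q(F'_W)$, where $Q$ is chosen for $\Lambda=SS(F'_W)$. In both cases $G\to F'$ is invertible at $p$, and the closed subset $SS(G)\cap A$ of $A$ lies in $N$. So the morphism extends by zero from $N$ to $A$. $\square$

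**4.2. Proposition.** *If $A$ is compact and $B\subset A$ is closed, then $\mathcal M(A)\to\mathcal M(B)$ is a Karoubi quotient.*

*Proof.* Let $\mathcal C\subset\mathcal M(A)$ be a stable subcategory whose objects vanish on $B$. Assume that for every $F\in\mathcal M(A)$ and $p\in A\smallsetminus B$, some morphism $G\to F$ with $G\in\mathcal C$ is invertible at $p$. We claim that $\mathcal M(A)/\mathcal C\to\mathcal M(B)$ is fully faithful.

Fix $H,F\in\mathcal M(A)$. For an arrow $G\to F$ with $G\in\mathcal C$, write $F/G$ for its cone. These arrows form a filtered category. By [NS] I.3.3 and the compactness of $A$, the mapping spectrum in the quotient is
$$\operatorname{colim}_G R\Gamma(A,\mathcal Hom(H,F/G))=R\Gamma(A,\mathcal H),\qquad \mathcal H:=\operatorname{colim}_G\mathcal Hom(H,F/G).$$
On $B$ we have $\mathcal H=\mathcal Hom(H,F)$. Let $p\notin B$. Given $G\to F$, choose $G'\to F/G$ invertible at $p$, with $G'\in\mathcal C$. The fiber of $F\to(F/G)/G'$ belongs to $\mathcal C$, and $(F/G)/G'$ vanishes at $p$. So $\mathcal H_p=0$. Therefore $R\Gamma(A,\mathcal H)=R\Gamma(B,\mathcal Hom(H,F))$, as claimed.

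By 4.1, the claim applies to the kernel of $\mathcal M(A)\to\mathcal M(B)$. In particular, the essential image $\mathcal E\subset\mathcal M(B)$ is a stable subcategory. Now apply the claim to $(B,\emptyset,\mathcal E)$ in place of $(A,B,\mathcal C)$. This is allowed by 4.1, since $\mathcal E$ contains the image of $\mathcal P(X)$. We get $\mathcal M(B)/\mathcal E=0$, so every object of $\mathcal M(B)$ is a summand of an object of $\mathcal E$. $\square$

**4.3. Theorem.** *The morphism*
$$\tilde\varepsilon:K(\mathcal M(A))\to R\Gamma(A,\mathcal L(K))$$
*is an equivalence for non-connective $K$-theory. If $A$ is compact, it is an equivalence for every localizing invariant.*

*Proof.* By 3.3, we must show that $K(\mathcal M(A))\to\mathcal K(A)$ is an equivalence.

Consider the functor $A\mapsto K(\mathcal M(A))$ on compact subsets. It vanishes on $\emptyset$, and it satisfies Mayer–Vietoris by 4.2 and 1.1. It satisfies the colimit condition of 1.2, because $K$ commutes with filtered colimits. So it is a sheaf. Its morphism to $\mathcal K$ is an equivalence on stalks, which settles the compact case.

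In general, choose a proper continuous function $r:A\to[0,\infty)$. Let $A'$ and $A''$ be the unions of the compact sets $r^{-1}[m,m+1]$ over even and over odd $m$, respectively. Then
$$\mathcal M(A)=\mathcal M(A')\times_{\mathcal M(A'\cap A'')}\mathcal M(A'').$$
Each of $A'$, $A''$ and $A'\cap A''$ is a topological disjoint union of compact sets. The theorem holds for these three, because $K$-theory commutes with products. The functor $\mathcal M(A')\to\mathcal M(A'\cap A'')$ is a product of Karoubi quotients. By 1.1, $K$ preserves the fiber product, and the theorem follows for $A$. $\square$

To obtain (0.1.3), take sections over $X$ of the fiber sequence $q_!\mathcal K\to i^*\mathcal K\to(q|_S)_*(\mathcal K|_S)$, which exists for any conic sheaf. Then use (3.3.1), the theorem, and $\mathcal M(X)=\mathcal P(X)$.

## 5. The $\varepsilon$-class as an obstruction

Here we prove 0.1(c), by measuring what is lost when the support of a cycle is forgotten.

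**5.1.** A *box* is a non-empty subset of $S$ which, in some chart, has the form
$$\Omega=S\cap(U\times\operatorname{Int}\gamma^\circ),\qquad U=(y_0+\operatorname{Int}\gamma)\cap\{t<c\},$$
where $\gamma$ is a cone and $t\in\operatorname{Int}\gamma^\circ$. Boxes are contractible and form a base of the topology of $S$.

**Lemma.** *Let $\Omega$ be a box, $\Lambda$ an isotropic set, and $\Sigma\subset\Lambda\cap\Omega$ a compact set. There is an isotropic $\Lambda^+$ such that $\Sigma^+:=\Lambda^+\cap S$ satisfies $\Sigma\subset\Sigma^+\subset\Omega$, and $H_k(\Omega,\Sigma^+)=0$ for $k<n$.*

*Proof.* Choose a non-empty convex polytope $B\subset U$ containing $q(\Sigma)$, and $c'<c$ with $t<c'$ on $B$. Choose a cone $\delta$ with $\delta^\circ\smallsetminus0\subset\operatorname{Int}\gamma^\circ$. If $\delta$ is close enough to $\gamma$, then $\Theta:=\operatorname{Int}\delta^\circ$ contains $t$ and the covectors of $\Sigma$, and the compact convex set $B^+:=(B+\delta)\cap\{t\le c'\}$ lies in $U$.

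Apply 2.3 to $\Lambda\cap q^{-1}(B)$ and $D=V\times\Theta$. For the resulting $\Lambda'$, the cohomology $H_c^*(\Lambda'\cap D)$ is free and concentrated in degree $n$. Put
$$\Lambda''=\{(y+z,\xi):(y,\xi)\in\Lambda',\ (z,\xi)\in SS(\mathbb Z_\delta),\ t(y+z)\le c'\},$$
$$\Lambda^+=\Lambda''\cup\{(y,\xi+st):(y,\xi)\in\Lambda'',\ t(y)=c',\ s\ge0\}.$$
These sets are closed, conic and subanalytic. They are isotropic: the Liouville form pulls back to $\xi\,dy+\xi\,dz=0$ in the first formula, and to $\xi\,dy+s\,d(t(y))=0$ in the second. Also $\Lambda^+\subset B^+\times\delta^\circ$ and $q(\Lambda^+)=B^+$. Thus $\Sigma\subset\Sigma^+\subset\Omega$.

Divide $\Lambda^+$ into three parts, each closed in the complement of the preceding ones.

(1) The part over $\{t=c'\}$. Every line in the fiber direction $t$ meets it in a closed half-line or not at all. So its $H_c^*$ vanishes.

(2) The part over $\{t<c'\}$ with $\xi\in\partial\delta^\circ$. For fixed $\xi$, it is the intersection of $\{t<c'\}$ with the sum of a compact set and $\delta\cap\xi^\perp$. Choose $0\ne v\in\delta\cap\xi^\perp$; then $t(v)>0$. Every line parallel to $v$ meets this set in a half-open interval or not at all. So $H_c^*$ vanishes for each $\xi$, hence for the whole part.

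(3) The part over $\{t<c'\}$ with $\xi\in\Theta$. Here $z=0$, so this part is $\Lambda'\cap D$.

Hence $H_c^*(\Lambda^+)$ is free and concentrated in degree $n$. The intersection of $\Lambda^+$ with the closed unit disc bundle retracts onto $B^+$, so it is contractible. Therefore
$$H_c^*(\Lambda^+)=\tilde H^{*-1}(\Sigma^+)=H^*(\Omega,\Sigma^+),$$
and universal coefficients finish the proof. $\square$

**5.2.** Let $\mathcal N(C)$ be the restriction to $S$ of the cone of $\mathcal L(C)\to q^*C^!_X$.

**Proposition.** *Let $C$ be connective and $A\subset S$ locally closed. Then $R\Gamma_c(A,\mathcal N(C))$ and $R\Gamma(A,\mathcal N(C))$ have $\pi_j=0$ for $j\le0$.*

*Proof.* For a box $\Omega$, Poincaré duality in dimension $2n-1$ gives
$$H_c^k(\Omega,\mathcal N(\mathbb Z))=\operatorname{colim}_\Lambda H_{n-1-k}(\Omega,\Lambda\cap\Omega).$$
By 5.1, this vanishes for $k\ge0$.

It follows that $H^k(S,\mathcal F\otimes\mathcal N(\mathbb Z))=0$ for all abelian sheaves $\mathcal F$ and all $k\ge0$. Indeed, this holds for large $k$, uniformly in $\mathcal F$, by finiteness of dimension. Write $\mathcal F$ as a quotient of a direct sum of sheaves $\mathbb Z_\Omega$, with kernel $\mathcal F'$. For $k\ge0$, the group $H^k$ for $\mathcal F$ embeds into the group $H^{k+1}$ for $\mathcal F'$. So descending induction applies.

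Taking $\mathcal F=\mathbb Z_A$ proves the assertion on $R\Gamma_c$ for $C=\mathbb Z$. By 2.4(ii),
$$R\Gamma_c(A,\mathcal N(C))=R\Gamma_c(A,\mathcal N(\mathbb S))\otimes C,$$
and the first factor on the right is bounded below. The Hurewicz theorem gives the assertion for $\mathbb S$, hence for every connective $C$.

Finally, exhaust $A$ by compact sets $A_m$. The tower $R\Gamma(A_m,\mathcal N(C))$ has $1$-connective terms. Its fibers $R\Gamma_c(A_{m+1}\smallsetminus A_m,\mathcal N(C))$ are $1$-connective too, so the transition maps are surjective on $\pi_1$. Hence the limit is $1$-connective. $\square$

**5.3.** Let $K$ be non-connective $K$-theory, and let $K^{cn}$ be the connective cover of $K(\mathcal P)$. For locally closed $A\subset S$, set
$$h(A):=\pi_0R\Gamma(A,q^*(K^{cn})^!_X).$$
This is a twisted generalized cohomology group of $A$. A microsheaf $F\in\mathcal M(A)$ has a class $\varepsilon(F)\in h(A)$, and by (3.2.1) a characteristic cycle $CC(F)\in H^0(A,\mathcal L\otimes K_0)$. By 3.3(iii), one may use $\varepsilon^\mu$ in place of $\varepsilon$ in (i) and (ii) below.

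**Theorem.** *(i) Every element of $h(A)$ is $\varepsilon(F)$ for some $F\in\mathcal M(A)$.*

*(ii) Let $A$ be compact and $B\subset A$ closed. An object $F\in\mathcal M(B)$ extends to $A$ if and only if $\varepsilon(F)$ comes from $h(A)$.*

*(iii) A cycle in $H^0(A,\mathcal L\otimes K_0)$ is the characteristic cycle of a microsheaf on $A$ if and only if its class in $H^n(A,q^*\mathrm{or}_X\otimes K_0)$ lifts to $h(A)$.*

*(iv) If $K_j(\mathcal P)=0$ for $j<0$, then $K_j(\mathcal M(A))\cong\pi_jR\Gamma(A,q^*K^!_X)$ for all $j<0$.*

*Proof.* By 4.3 and 2.4(ii), $K_0(\mathcal M(A))=\pi_0R\Gamma(A,\mathcal L(K^{cn}))$. Every element of this group is the class of an object, since $\mathcal M(A)$ is Karoubian. By 5.2, for connective $C$ the morphism $\mathcal L(C)\to q^*C^!_X$ is surjective on $\pi_0R\Gamma$. It is bijective on $\pi_jR\Gamma$ and $\pi_jR\Gamma_c$ for $j<0$. This gives (i) and (iv).

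By 4.2 and Thomason's theorem, $F$ in (ii) extends exactly when its class in $K_0$ does. The obstruction lies in $\pi_{-1}R\Gamma_c(A\smallsetminus B,\mathcal L(K^{cn}))$. The bijection above carries it to the obstruction to extending $\varepsilon(F)$.

In (iii), the obstruction to lifting the cycle to $K_0(\mathcal M(A))$ lies in $\pi_{-1}R\Gamma(A,\mathcal L(\tau_{\ge1}K))$. The bijection carries it to the obstruction to lifting the cohomology class to $h(A)$. $\square$

*Example.* Let $\mathcal P$ consist of perfect complexes over $\mathbb Z$, and let $n\ge6$. Since $\mathbb{CP}^2$ embeds in $\mathbb R^7$, its $(n-2)$-fold suspension $A$ embeds in $\mathbb R^{n+5}$, hence in a ball in $S$. By 5.2, a generator $\alpha$ of $H^n(A,\mathbb Z)$ is the class of a cycle defined near $A$. The map $\mathbb S\to K(\mathbb Z)$ is bijective on $\pi_0$ and $\pi_1$, so the first Postnikov invariant of $K(\mathbb Z)$ is $Sq^2$. As $Sq^2\alpha\ne0$, this cycle is not the characteristic cycle of any microsheaf.

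## 6. Two counterexamples

**6.1. Proposition.** *If $n\ge2$ and $K_0(\mathcal P)\ne0$, there is an open conic subanalytic $E\subset T^*X$ such that $\mathcal P^\mu(E)$ is not Karoubian.*

*Proof.* Suppose first that $n=2$. In a chart, take an open disc $D_1$ and a closed disc $D_2$ whose boundary circles $C_1,C_2$ cross at two points $a,b$. Choose $m_1\in C_1\cap\operatorname{Int}D_2$ and $m_2\in C_2\cap D_1$.

Let $Z_1\subset S$ be the union of the outward conormal of $C_1$ and the fiber over $m_1$. Let $Z_2$ be the union of the inward conormal of $C_2$ and the fiber over $m_2$. These are disjoint graphs. Let $E$ be the open cone over $S\smallsetminus(Z_1\cup Z_2)$.

Pick $M\in\mathcal P$ with $[M]\ne0$ in $K_0$. Set
$$Y_0=D_2\smallsetminus(D_1\cup m_1),\qquad Y_1=(D_1\cap D_2)\smallsetminus m_2,\qquad Y_2=D_1\smallsetminus D_2,$$
and $F_k=M_{Y_k}[k]$. There are boundary morphisms
$$F_0\xrightarrow{\ v\ }F_1\xrightarrow{\ u\ }F_2.$$
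Their cones are shifts of $M_{D_2\smallsetminus\{m_1,m_2\}}$ and $M_{D_1\smallsetminus m_2}$. So $u$ and $v$ are invertible in $\mathcal P^\mu(E)$.

The morphism $v$ factors through $M_I$, where $I=Y_0\cap\bar Y_1=(C_1\cap D_2)\smallsetminus m_1$. The morphism $u$ factors through $M_J[1]$, where $J=Y_1\cap\bar Y_2=(C_2\cap D_1)\smallsetminus m_2$. Each of $I$ and $J$ consists of two arcs, one ending at $a$ and one at $b$. Accordingly $v=v_a+v_b$ and $u=u_a+u_b$. The closures of $I_b$ and $J_a$ are disjoint, so $u_av_b=0$. Likewise $u_bv_a=0$. In particular, $uv_a=u_av$.

Consider the endomorphism $e=u_au^{-1}$ of $F_2$ in $\mathcal P^\mu(E)$. It is idempotent:
$$(1-e)e=u_bu^{-1}u_au^{-1}=u_bv_av^{-1}u^{-1}=0.$$
Since $u_b$ vanishes near $a$, we have $e=1$ at the points of $E$ over $a$. Similarly, $e=0$ over $b$.

Near $a$ and near $b$, the set $Y_2$ is an open quadrant in suitable coordinates. So $SS(F_2)\cap E\cap S$ consists of two open arcs $\alpha_a$ and $\alpha_b$, lying in the fibers over $a$ and $b$. Each arc joins $Z_1$ to $Z_2$ and has multiplicity $\pm[M]$ in $CC(F_2)$.

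Suppose $e$ had an image, represented by $F\in\mathcal P(X)$. By 3.2, $CC(F)|_S$ would be a $1$-cycle on the graph $Z_1\cup\alpha_a\cup Z_2$ with coefficient $\pm[M]$ on $\alpha_a$. This is impossible, since $\alpha_a$ is the only edge joining $Z_1$ to $Z_2$.

For $n>2$, take an analytic embedding $\iota$ of a $2$-sphere $Y$ into $X$, and construct $E\subset T^*Y$ and $e$ as above. Let $E'\subset T^*X$ be the complement of the set of covectors over $Y$ whose restriction to $Y$ lies outside $E$. By [KS] 5.4.4, the complexes whose micro-support misses $E'$ are exactly the $\iota_*G$ with $SS(G)\cap E=\emptyset$. So $\iota_*$ and $\iota^*$ exhibit $\mathcal P^\mu(E)$ as a retract of $\mathcal P^\mu(E')$, and $\iota_*e$ does not split. $\square$

**6.2.** We show that the theorem in 4.3 does not extend to all open conic sets. Let $X$ be a surface, and let $\mathcal P$ consist of perfect complexes over $\mathbb C$. In a chart, choose open annuli $U_k$ with disjoint closures that converge to the origin and lie in the region
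$$\{x_1>0,\ 0<x_2<e^{-1/x_1}\}.$$
Put $U=\bigsqcup U_k$ and $E=q^{-1}(U)\cup(T^*X\smallsetminus X)$.

Let $F\in\mathcal M(E)$. Since $S$ is compact, the support of $F|_S$ projects into a compact subanalytic set of dimension $\le1$. By Puiseux expansion, such a set misses the above region near the origin. So $F|_{U_k}$ is locally constant for large $k$. Traces of monodromy therefore define a homomorphism
$$K_0(\mathcal M(E))\to\textstyle\prod_k\mathbb C\big/\bigoplus_k\mathbb C.$$

Any local system on $U$ glues with zero on $T^*X\smallsetminus X$ to give an object of $\mathcal M(E)$. Take the trivial local system of rank two, and the one with monodromy $\operatorname{diag}(2,\frac12)$ on every annulus. The homomorphism above distinguishes their classes.

Their images in $\pi_0R\Gamma(E,\mathcal K)$ come, through $s:i_*K_X\to\mathcal K$, from
$$\pi_0R\Gamma(U,K)=\textstyle\prod_k(\mathbb Z\oplus\mathbb C^\times).$$
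There the class of a local system records only its rank and the determinant of its monodromy. So the two images coincide, and $\tilde\varepsilon$ is not injective on $K_0(\mathcal M(E))$.
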